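\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.75em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ee}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
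\newcommand{\sump}{\sideset{}{'}\sum}
\newcommand{\ns}{\nabla^{\mathrm{sym}}}

\title{Positive Einstein Four-Manifolds with Generic Holonomy\\ and No Killing Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Einstein metrics of positive scalar curvature with holonomy
\(SO(4)\) and without Killing fields, even locally, on
\(\#_N(S^2\times S^2)\) and \(\#_N(\CP^2\#\overline{\CP}{}^2)\) for every
sufficiently large \(N\). The background consists of \(N\) Euclidean
Schwarzschild caps and two Atiyah--Hitchin caps of size \(\ee\asymp1/N\),
attached to a circle fibration over the spherical suspension of
\(\mathbb{RP}^2\). Its coefficients are Green sums over the centers of the
caps. When the centers nearly minimize a Coulomb energy, the residual is
\(o(\ee^{1/2})\). Homogenization bounds the Green operator uniformly, modulo
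translations of the caps, and the nonlinear terms lose a factor
\(\ee^{-1/2}\). The correction is therefore a convergent series. Maximizing
the reduced action over the centers removes both the translation
obstructions and the gauge term.
\end{abstract}

\section{Introduction}

Until recently, the known positive Einstein metrics on closed simply
connected four-manifolds were round, K\"ahler~\cite{Tian}, or one of two
toric conformally K\"ahler metrics~\cite{Page,CLW}. Infinitely many further
examples were found in 2026~\cite{LiSun,Ozuch,BL,ChuStern}, all invariant
under a two-torus. Each of these metrics thus has a K\"ahler structure or a
continuous symmetry. To our knowledge it has remained open whether one of
the two must be present. We show that both can be absent.

Let \((S,\gamma)\) be the unit sphere in \(\mathbb R\oplus\mathbb R^3\), and
let \(\iota(x_0,x)=(x_0,-x)\). The quotient \(S/\iota\) is the spherical
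suspension of \(\mathbb{RP}^2\), singular at the two poles. Over its regular
part we take a fibration by circles of length \(8\pi\ee\), whose orientation
is reversed by \(\iota\). We replace \(N\) fibers by Schwarzschild caps and
close the two ends by Atiyah--Hitchin caps. Seen from \(S\), these are
\(2N\) masses \(\ee\) and two masses \(-4\ee\). They balance the Einstein
constant \(1\) when
\begin{equation}\label{eq:eps}
4\pi\ee(2N-8)=\operatorname{Vol}(S)=2\pi^2 .
\end{equation}
A configuration \(p\) of centers determines an explicit background metric
\(g_p\).

\begin{theorem}[Positive Einstein metrics without Killing fields]
\label{thm:main}
There exists \(N_0\) such that, for every \(N\ge N_0\), each of the manifolds
\[
\#_N(S^2\times S^2),\qquad \#_N(\CP^2\#\overline{\CP}{}^2)
\]
carries a smooth metric \(g_N\) with \(\Ric(g_N)=g_N\) and the following
properties.
\begin{enumerate}
\item No open subset carries a nonzero Killing field. In particular, the
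isometry group is finite.
\item The holonomy group is \(SO(4)\), and \(g_N\) is not Hermitian for any
complex structure.
\item The volume is \((2\pi^4+o(1))/N\), and the metrics converge to
\(S/\iota\) in the Gromov--Hausdorff sense.
\item For a suitable configuration \(p\), one has
\(g_N=g_p+\sum_{n\ge1}h_n\), where the \(h_n\) are given by the recursion
\eqref{eq:recursion} and \(\|h_n\|_{C^0}\le(CN^{-1/60})^n\).
\end{enumerate}
\end{theorem}

By Freedman's theorem, every closed simply connected smooth four-manifold
with signature zero and sufficiently large \(b_2\) is homeomorphic to one of
these manifolds.

The scheme comes from the work of Fu, Liu, Xiao and Yau~\cite{FLXY} on
Kummer K3 surfaces. They insert radial caps whose defect is spread into a
smooth density. The leading correction is then a Green sum over the centers,
and all later corrections follow from a recursion. The constants in the
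recursion blow up as the caps shrink, but the residual is small enough to
compensate. We apply these three ideas to the full Einstein equation, with a
number of caps tending to infinity. In the norms of
Section~\ref{subsec:norms}, the residual \(f_p\), the Green operator
\(\mathbb G_p\), and the term \(Q_j\) of degree \(j\) satisfy
\[
\|f_p\|_{\cY}\le C\ee^{1/2+1/60},\qquad
\|\mathbb G_p\|_{\cY\to\cX}\le C,\qquad
\|Q_j\|\le(C\ee^{-1/2})^{j-1}.
\]
In~\cite{FLXY} the equation is scalar and unobstructed, and the metric is
already known to exist. Here each Schwarzschild cap has three obstructions.
We remove them by showing that the reduced Einstein--Hilbert action equals
a Coulomb energy up to a controlled error. No crystalline structure or
nondegeneracy of the minimizing configurations is needed. The negative
masses at the poles attract the other centers, so the energy is unbounded
below on general configurations. Icosahedral symmetry makes it bounded
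below.

Li and Sun~\cite{LiSun} determine which closed simply connected
four-manifolds carry toric Einstein metrics, and their list contains the
manifolds of Theorem~\ref{thm:main}. Ozuch~\cite{Ozuch},
Broder--Lafuente~\cite{BL}, and Chu--Stern~\cite{ChuStern} also construct
toric Einstein metrics on \(\#_N(S^2\times S^2)\). These arguments reduce
the equation to the two-dimensional orbit space, so they cannot dispense
with the torus. Static solutions with several black holes and positive
cosmological constant are found numerically in~\cite{DGSW} and constructed
in~\cite{LR,Static}; they have a Killing field by definition. Metrics with
generic holonomy and no Killing field are familiar for negative Einstein
constant~\cite{Anderson,FP}, where Bochner's theorem excludes Killing fields.

The use of Atiyah--Hitchin caps at the singular points of a
three-dimensional limit follows Foscolo~\cite{Foscolo}, who constructs
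hyper-K\"ahler metrics on K3 collapsing to \(T^3/\mathbb Z_2\). Replacing
the dust of a closed universe by black holes is an idea of Lindquist and
Wheeler~\cite{LW}, and our superposition of conformal factors is of
Brill--Lindquist type~\cite{BrL}. The linear analysis is a tensor version of
the homogenization of Cioranescu and Murat~\cite{CM}. The separation of the
centers uses an averaging argument of Lieb; see~\cite{RNS}. The number of
bubbles is used as the large parameter of a variational reduction by Wei
and Yan~\cite{WY}.

Section~\ref{sec:geometry} describes the manifolds and the configurations.
Section~\ref{sec:background} constructs the background and computes its
residual and action. Section~\ref{sec:green} proves the linear estimates,
and Section~\ref{sec:recursion} sums the recursion and chooses the centers.
Appendix~\ref{app} contains the linear theory on the two cap models.

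\section{Collapsed geometry and the configurations}\label{sec:geometry}

Define \(\ee\) by \eqref{eq:eps}, and put
\[
d=\ee^{1/3},\qquad R=d^{-1/20},\qquad L=R^{3/2},\qquad s=R\ee .
\]
Thus \(d\) is the mean spacing of the centers and \(s\) will be the gluing
radius. The number \(N\) is always large. Constants in \(\lesssim\) and
\(O(\cdot)\), and the rates in \(o(1)\), are independent of \(N\) and of the
configuration. We write \(\Delta=\dv\nabla\).

\subsection{The circle fibration and the cap models}

Let \(\sigma_1,\sigma_2,\sigma_3\) be the standard left-invariant forms on
\(SO(3)\). Let \(SO(2)\) be the rotations about the third axis, so that
\(\sigma_1^2+\sigma_2^2\) is the unit metric on \(SO(3)/SO(2)=S^2\). With
\(\mathsf D\subset SO(3)\) the diagonal subgroup, set
\[
Y=(0,\pi)\times SO(3)/\mathsf D,\qquad \theta=8\ee\sigma_3,\qquad
g_0=\gamma+\theta^2 .
\]
The double cover \((0,\pi)\times SO(3)/(\mathsf D\cap SO(2))\) is a principal
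circle bundle over \(S\) minus the poles. The first coordinate \(t\) is the
distance to the north pole, and the fibers have length \(8\pi\ee\). The deck
transformation covers \(\iota\) and sends \(\theta\) to \(-\theta\). The
curvature \(F=d\theta\) is closed and coclosed, with \(|F|=8\ee/\sin^2t\).
We compute on this double cover, with tensors invariant under the deck
transformation.

The Euclidean Schwarzschild metric of mass \(m\) is
\begin{equation}\label{eq:schw}
V\,d\tau^2+V^{-1}dr^2+r^2g_{S^2},\qquad V=1-2m/r,\qquad
\tau\in\mathbb R/8\pi m\mathbb Z .
\end{equation}
It is complete and Ricci-flat on \(\mathbb R^2\times S^2\).

We use the following facts about the Atiyah--Hitchin manifold
\(\mathcal A\)~\cite{AH,GM}. It is a complete hyper-K\"ahler manifold with an
isometric action of \(SO(3)\). It is equivariantly diffeomorphic to the
normal bundle of the Veronese surface \(\mathbb{RP}^2\subset S^4\). The
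principal orbits are \(SO(3)/\mathsf D\), and the circle of rotations about
the first axis collapses on \(\mathbb{RP}^2\). After scaling, its metric is
\begin{equation}\label{eq:AH}
(1-8\ee/\rho)\bigl(d\rho^2+\rho^2(\sigma_1^2+\sigma_2^2)\bigr)
+(1-8\ee/\rho)^{-1}\theta^2+O(e^{-c\rho/\ee})
\end{equation}
for large \(\rho/\ee\), with the corresponding bounds on all derivatives.

\subsection{The closed manifolds}

Attach a copy of \(\mathcal A\) to each end of \(Y\) by means of
\eqref{eq:AH}. At the south end there are two choices. We may use the same
identification as at the north end, or compose it with the half-turn of the
fibers, which exchanges the first two axes. Next replace neighborhoods
\(S^1\times B^3\) of \(N\) fibers by \(B^2\times S^2\), using local
trivializations of the fibration. Call the result \(M\). The analysis below
is the same for both choices.

\begin{lemma}[Diffeomorphism type]\label{lem:top}
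The first choice gives \(\#_N(S^2\times S^2)\). The second gives
\(\#_N(\CP^2\#\overline{\CP}{}^2)\).
\end{lemma}

\begin{proof}
In the first case the manifold before surgery is the boundary of a tubular
neighborhood of \(\mathbb{RP}^2\) in \(S^4\times\mathbb R\). This is a spin
five-manifold with one handle of each index \(0,1,2\). A fiber reverses the
first axis, so it generates the fundamental group \(\mathbb Z_2\). The
surgeries attach \(N\) two-handles. The first cancels the one-handle,
because homotopic embedded circles in a four-manifold are isotopic. The
framed fibers are mutually isotopic and the two spin structures differ on
them, so one spin structure extends over all the handles. The five-manifold
thus becomes a boundary connected sum of \(N\) copies of \(S^2\times B^3\).

In the second case the manifold before surgery is the unit sphere \(S^4\) of
trace-free symmetric \(3\times3\) matrices, and the third axis is the middle
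eigenline. Under \(SO(2)\) these matrices split as
\(\mathbb R\oplus\mathbb C_1\oplus\mathbb C_2\), with weights as indicated.
The unit circle of \(\mathbb C_2\) is a fiber. At a point \(A\) of it,
neighboring fibers are displaced along \(\mathbb R\) and along
\([X,A]\in\mathbb C_1\), where \(X\perp\mathfrak{so}(2)\) is fixed. The
latter vectors turn once as \(A\) goes round the circle. Hence the framing
is the twisted one, and every surgery adds a summand
\(\CP^2\#\overline{\CP}{}^2\).
\end{proof}

\subsection{Icosahedral configurations}

Let \(I_h=\{\pm1\}\times A_5\subset O(3)\) be the full icosahedral group, and
let \(\Gamma=O(1)\times I_h\). This group has order \(240\) and contains
\(\iota\). It preserves no nonzero linear function and no nonzero Killing
field on \(S\). The quotient \(\Gamma/\iota\) acts isometrically on
\((Y,g_0)\), compatibly with the two ends. Here \(A_5\) acts on the left, and
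\(O(1)\) acts by \(t\mapsto\pi-t\), composed with the half-turn in the second
case.

Besides free orbits we use \emph{axial} orbits. These are the orbits of
\((\cos t,x\sin t)\), \(0<t<\pi/2\), where \(x\in S^2\) is a vertex, face
center, or edge midpoint of the icosahedron. They have \(24\), \(40\), or
\(60\) points. We also allow the orbit of \(30\) edge midpoints on the
equator. The Chinese remainder theorem gives a representation
\[
2N=240n_0+24n_1+40n_2+60n_3+30n_4,\qquad 0\le n_1,n_2,n_3\le4,\quad
n_4\in\{0,1\}.
\]
Fix one, and let \(\mathcal C\) be the manifold of \(\Gamma\)-invariant sets
of \(2N\) distinct points with these numbers of orbits. Its tangent vectors
are all the \(\Gamma\)-equivariant assignments of velocities.

For \(p\in\mathcal C\), list these points and the two poles as \(p_i\). Put
\(q_i=-4\) at the poles and \(q_i=1\) otherwise. A primed sum omits the
poles. Write \(\rho_i=\dist(\cdot,p_i)\) and \(r_{ij}=\dist(p_i,p_j)\).

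\subsection{The Green sums and the energy}

Fix a smooth \(\nu_0\ge0\), equal to one on \([0,\frac12]\) and supported in
\([0,1)\). Let \(\nu(r)\) be the multiple of \(\nu_0(r/d)\) which is a
probability density on \(S\). We identify radial kernels with their
convolution operators. Let \(G_0\) be the mean-zero Green kernel of
\(-\Delta\). The \emph{screened potential} \(k\) is the radial solution of
\(-\Delta k=4\pi(\delta-\nu)\) supported in \(r\le d\). It satisfies
\begin{equation}\label{eq:k}
k\ge0,\qquad |\nabla^j(k-\cot r)|\lesssim d^{-1-j}\quad(r\le d),\qquad
4\pi(\nu f-f)=k*\Delta f .
\end{equation}
Put \(k_2=k+\nu k\). Then \(k_2\ge0\), \(k_2=1/r+O(1/d)\), and \(k_2=0\) for
\(r\ge2d\).

The smeared density \(\mu=4\pi\ee\sum q_i\nu(\rho_i)\) has mean one by
\eqref{eq:eps}. On functions modulo constants, let
\[
G=\tfrac32(-\Delta+2)^{-1}-\tfrac12(-\Delta-2)^{-1},
\]
with values of mean zero. Its multiplier at the eigenvalue \(\lambda\) of
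\(-\Delta\) is \((\lambda-4)/(\lambda^2-4)\). On nonconstant
\(\Gamma\)-invariant harmonics one has \(\lambda\ge8\), so the multiplier is
comparable to \(1/\lambda\). Define
\[
u=-G\mu,\qquad
\varphi=\bigl((-\Delta-2)^{-1}-(-\Delta+2)^{-1}\bigr)(\mu-1),\qquad
\alpha=\frac{\varphi-u}2,\quad\beta=\frac{\varphi+u}2 .
\]
These functions have mean zero and solve
\begin{equation}\label{eq:macro}
\Delta u=\mu-1+\beta-7\alpha,\qquad \Delta\varphi=-8\alpha .
\end{equation}
With the mean-zero kernel \(\cG=G_0+\nu^2(G-G_0)=1/(4\pi r)+O(1)\), define
\begin{equation}\label{eq:energy}
\begin{aligned}
\cE(p)&=(4\pi\ee)^2\sum_{i\ne j}q_iq_j\cG(r_{ij})\\
&=\int_S\mu\,G\mu+4\pi\ee^2\sum_{i\ne j}q_iq_jk_2(r_{ij})+c_N .
\end{aligned}
\end{equation}
The second line holds because \(\cG-\nu^2G-k_2/4\pi\) is a constant of size
\(O(d^2)\). The number \(c_N=O(d^2)\) is independent of \(p\).

\subsection{Configurations of nearly minimal energy}

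\begin{lemma}[Separation]\label{lem:sep}
The energy attains its minimum on \(\mathcal C\), and
\(\cD=\{\cE\le\min\cE+\ee/L\}\) is compact. There is \(c_0>0\) such that
every \(p\in\cD\) satisfies
\begin{equation}\label{eq:sep}
\|\mu-1\|_{H^{-1}}\lesssim d,\qquad
\sum_{0<r_{ij}<c_0d}\frac{\ee}{r_{ij}}\lesssim\frac1L .
\end{equation}
In particular, \(r_{ij}\gtrsim L\ee\gg s\) for \(i\ne j\).
\end{lemma}

\begin{proof}
Let \(p_i\) lie at distance \(r>0\) from the nearer pole. Its \(I_h\)-orbit
is an icosahedron or has at least \(20\) points, and it has \(120\) points if
\(\Gamma p_i\) is free. Distances in this orbit are at most \(r\) times the
corresponding chords of \(S^2\). For the icosahedron, the reciprocal chords
from one vertex have sum \(5/1.0514\ldots+5/1.7013\ldots+1/2>8.1\). Thus
\begin{equation}\label{eq:thomson}
\sum_{p_j\in\Gamma p_i,\ j\ne i}\frac1{r_{ij}}\ge\frac{8.1}r,
\end{equation}
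and \(8.1\) can be replaced by \(59\) for a free orbit. The pole and \(p_i\)
contribute \(-8k_2(r)\) to the last sum in \eqref{eq:energy}. Therefore
\[
\cE\ge c\|\mu-1\|_{H^{-1}}^2+c\ee^2\sump_{i\ne j}k_2(r_{ij})-Cd^2,
\]
so \(\cE\) is proper and bounded below.

Let \(\Sigma\) be the open set where \(\dist(x,gx)<c_1d\) for some
\(g\in\Gamma\setminus\{1\}\). It lies in finitely many slabs of width
\(O(c_1d)\). Fix \(c_1\) so small that \(\nu\one_\Sigma\le\frac12\). The
trace theorem gives \(\|\one_\Sigma\|_{H^{-1}}\lesssim d\). Fix the nonfree
orbits, and choose the free orbits independently and uniformly in
\(S\setminus\Sigma\). The expected energy is then \(O(d^2)\). This proves the
first estimate in \eqref{eq:sep}. The function \((\dist(x,\cdot)+d)^{-1}\)
and the kernel \(\nu G\) have \(H^1\)-norm \(O(d^{-1/2})\). Consequently, on
\(\cD\),
\begin{equation}\label{eq:pot0}
\sum\frac{\ee}{\rho_i+d}\lesssim1,\qquad |\nu G\mu|\lesssim d^{1/2}.
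\end{equation}

Let \(O=\Gamma p_i\) be a free orbit. Moving it to \(\Gamma x\) changes
\(\cE\) by \(1920\pi\ee(\Psi_O(x)-\Psi_O(p_i))\), where
\(\Psi_O=\Phi_O+\Theta\) and
\[
\Phi_O=4\pi\ee\sump_{p_j\notin O}\cG(\rho_j),\qquad
\Theta(x)=2\pi\ee\sum_{g\ne1}\cG(\dist(x,gx))
-16\pi\ee\sum_{\text{poles}}\cG(\rho_j(x)).
\]
Outside \(\Sigma\) one has \(\Theta\le Cd^2\). By \eqref{eq:thomson},
\(\Theta(x)\ge\frac\ee4\sum_{g\ne1}\dist(x,gx)^{-1}-C\ee\) on free orbits.
Since \(|\Delta(G-G_0)|\lesssim1/r\), equations \eqref{eq:k} and
\eqref{eq:pot0} give
\begin{equation}\label{eq:mean}
\nu\Phi_O=\Phi_O-\ee\sump_{p_j\notin O}k(\rho_j)+O(d^2).
\end{equation}
For a large constant \(C'\), the function \(\Phi_O+C'd^2\one_\Sigma\)
therefore exceeds its \(\nu\)-average at every point of \(\Sigma\). It is
lower semicontinuous, so it attains its minimum outside \(\Sigma\). Hence
\begin{equation}\label{eq:inf}
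\inf\Psi_O\le\min\Phi_O+Cd^2 .
\end{equation}
Call a pair of points other than poles \emph{close} if \(r_{ij}<2c_0d\).
Use \(\min\Phi_O\le\nu\Phi_O(p_i)\) in \eqref{eq:inf}, and take \(c_0\)
small. If \(p_i\) belongs to a close pair, then moving \(O\) lowers \(\cE\)
by at least \(c\ee^2\sum1/r_{ij}\), summed over the close neighbors of
\(p_i\). Go through the free orbits once, making this move whenever it is
available. Each original close pair with a member in a free orbit is
counted when the first such member is visited. The total gain is at most
\(\ee/L\). Thus \(\sum\ee/r_{ij}\lesssim1/L\) over these pairs. In
particular, a ball of radius \(4d\) contains \(O(1/d)\) points of free
orbits.

It remains to treat the boundedly many other points. The potential of the
free orbits is \(\nu G\mu+\ee\sum_{\text{free}}k_2(\rho_j)+O(d^2)\). It is at
least \(-Cd^{1/2}\) everywhere. It is \(O(1/L)\) at distance at least \(d^2\)
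from the free orbits; to see this, use \(\rho_j\ge r_{ij}/2\), where \(p_i\)
is the nearest free point. A free point within \(d^2\) of an axis has an
image within \(2d^2\), so there are only \(O(1/d)\) such points. We can
therefore move the axial orbits to positions where this potential is
\(O(1/L)\), at fixed positive distances from each other, the equator, and
the poles. By \eqref{eq:thomson}, the energy drops by at least
\(c\ee^2\sum1/r_{ij}-C\ee/L\), summed over pairs of points in nonfree
orbits. This bounds the contribution of those pairs. Pairs containing a
pole are bounded by close pairs through \eqref{eq:thomson}.
\end{proof}

From now on \(p\in\cD\). Put \(U_0=G_0\mu\), and define
\[
\begin{gathered}
n(x)=1+\#\{i:\rho_i(x)<10d\},\qquad z(x)=\sup_{B(x,2d)}(|\alpha|+|\beta|),\\
D(x)=d\,n(x)+\sup_{B(x,2d)}(|\nabla\alpha|+|\nabla\beta|+|\nabla U_0|),\qquad
e_i=d^2+\sum_{j:\,0<r_{ij}<4d}\frac\ee{r_{ij}} .
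\end{gathered}
\]
At the two poles, add \(1/L\) to \(e_i\). The next lemma remains true, with
the same proof, if the radii are enlarged by fixed factors. We use this
when comparing sums over the centers with integrals against \(n\).

\begin{lemma}[Bounds for the Green sums]\label{lem:fields}
One has \(e_i\le Cd^2+e_i'\), where \(e_i'\ge0\) and
\(\sum e_i'\lesssim1/L\). Moreover, \(\sum\ee/(\rho_i+\ee)\lesssim1\), and
\(|\nabla^j\alpha|+|\nabla^j\beta|\lesssim d^{1-j}\) for \(j\ge1\). Finally,
\begin{gather}
\|n\|_2+\|D\|_\infty\lesssim1,\qquad \|D\|_2+\|z\|_6\lesssim d,\qquad
\|z\|_\infty+\|\nabla\varphi\|_\infty\lesssim d^{3/5},\label{eq:fields}\\
d^2\|z\|_2+\int_SzD^2+\int_Snz^3\lesssim d^{31/10}=\ee/R^2 .\label{eq:cubic}
\end{gather}
\end{lemma}

\begin{proof}
Divide \(S\) into cells of volume comparable to \(d^3\) and diameter less
than \(c_0d\). If the cell \(c\) contains \(n_c\) centers, \eqref{eq:sep}
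gives \(\sum n_c(n_c-1)\lesssim d/(\ee L)\). Remove one center from each
occupied cell. The number of pairs within distance \(4d\) which contain a
remaining center is then \(O(d/(\ee L))\). This proves the assertion about
\(e_i\). It also gives \(n\le C+n'\), with \(\|n'\|_2^2\lesssim d\) and
\(n\lesssim1/d\). The bound on \(\sum\ee/(\rho_i+\ee)\) follows from
\eqref{eq:pot0} and \(e_i\lesssim1\).

The kernels defining \(\alpha,\beta,U_0\) have the singularity of a Green
function. Hence the \(j\)-th derivatives of these functions at \(x\) are
bounded by
\[
Cd^{1-j}\int_Sn\,(\dist(x,\cdot)+d)^{-2}\lesssim d^{1-j}.
\]
Their \(H^1\)-norms are \(O(d)\) by \eqref{eq:sep}, and their Laplacians are
\(O(n)\). The interior gradient estimate at scale \(d\) now gives
\(\|D\|_2\lesssim d\). Sobolev embedding gives \(\|z\|_6\lesssim d\) and
\(\|z\|_\infty\lesssim\|D\|_{10/3}\lesssim d^{3/5}\). The bound on
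\(\nabla\varphi\) follows from \eqref{eq:macro}.

For \eqref{eq:cubic}, put \(\delta=d^{11/10}\). As long as some free orbit
has \(\Psi_O(p_i)>\inf\Psi_O+\delta\), move it so as to lower \(\Psi_O\) by
at least \(\delta\). After \(O(1/\delta)\) moves we reach a configuration in
\(\cD\) where no such move is possible. We claim that
\(\|U_0\|_\infty\lesssim\delta\) for this final configuration.

By \eqref{eq:inf} it satisfies
\(\Phi_O(p_i)\le\min\Phi_O+2\delta\le2\delta\) for every free orbit. The sum
\(4\pi\ee\sum_{\text{free}}\Phi_{\Gamma p_i}(p_i)\) differs from \(\cE\) by
terms within a single orbit and terms involving a nonfree point or a pole.
These are \(O(d^2)\) by the bounds already proved. Hence some orbit has
\(\Phi_O(p_i)\ge-Cd^2\), and thus \(\min\Phi_O\ge-C\delta\). The function
\(U=\cG\mu\) equals \(\nu\Phi_O+O(d^2)\) for every \(O\). It follows that
\(U\ge-C\delta\), so \(\|U\|_1\lesssim\delta\). By \eqref{eq:mean}, also
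\(\Phi_O\ge-C\delta\) for every \(O\). Now apply \eqref{eq:mean} at \(p_i\)
with \(4d\) in place of \(d\). It shows that the nonnegative function
\(\Phi_O+C\delta\) has average \(O(\delta)\) on \(B(p_i,2d)\). Thus
\(U\lesssim\delta\) within distance \(d\) of every free point.

Up to \(O(d^2)\), the function \(U_0\) is the Coulomb potential of the
smeared free orbits. That potential is strictly subharmonic away from these
balls, so \(\max U\lesssim\delta+\|U-U_0\|_\infty\). On invariant harmonics
the multiplier taking \(U_0\) to \(U\) is
\(1-4\hat\nu^2(\lambda-1)/(\lambda^2-4)\ge8/15\). Therefore
\[
\|U-U_0\|_\infty\lesssim\|U-U_0\|_{H^2}\lesssim\|U\|_2
\lesssim(\delta\|U\|_\infty)^{1/2},
\]
and the claim follows. Both \(\alpha\) and \(\beta\) are multiples of \(U_0\)
plus convolutions of \(U_0\) with integrable kernels, so they too are
\(O(\delta)\).

For the original configuration we conclude that \(z\lesssim\delta+f\). Here
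\(f=\sum\ee/(\rho_j+d)\), summed over the old and new positions of the moved
points, so \(\|f\|_{5/2}\lesssim\ee/\delta=d^{19/10}\). Thus
\(\|z\|_2\lesssim\delta\) and
\(\int zD^2\lesssim\delta d^2+\|f\|_{5/2}\|D\|_{10/3}^2\lesssim d^{31/10}\).
Finally,
\[
\int nz^3\lesssim\delta^3
+\|n\|_2\bigl(\|f\|_{5/2}^{5/2}\|z\|_\infty^{7/2}\bigr)^{1/2}
\lesssim d^{33/10}.\qedhere
\]
\end{proof}

\section{The explicit background}\label{sec:background}

The background is exactly Schwarzschild or Atiyah--Hitchin near each center.
Elsewhere it is determined by two functions on \(S\).

\subsection{The radial interpolation}

Put \(\psi_i=1+\alpha(p_i)\) and \(\chi_i=1+\beta(p_i)\), except that
\(\psi_i=\chi_i=1\) at the poles. Define
\[
\begin{gathered}
a_i=\frac{\ee q_i\chi_i}{2\psi_i^2},\qquad
b_i=\frac{\ee q_i\chi_i^2}{2\psi_i^3},\qquad k_i=k(\rho_i),\\
\psi=1+\alpha+\sum a_ik_i,\qquad \chi=1+\beta-\sum b_ik_i,\qquad
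g[\psi,\chi,\theta]=\psi^4\gamma+(\chi/\psi)^2\theta^2 .
\end{gathered}
\]
Near a center other than a pole, use normal coordinates \(x\) and the
radially parallel fiber coordinate \(\tau\in\mathbb R/8\pi\ee\mathbb Z\).
Put \(\theta_i=d\tau\) and
\[
g_i=(\psi_i+a_i/\rho_i)^4|dx|^2
+\Bigl(\frac{\chi_i-b_i/\rho_i}{\psi_i+a_i/\rho_i}\Bigr)^2d\tau^2 .
\]
This is \eqref{eq:schw} in isotropic coordinates, with mass
\(m_i=\ee\chi_i/\psi_i\) and the correct period. At a pole, put
\(\theta_i=\theta\) and let \(g_i\) be the Atiyah--Hitchin metric. In both
cases set \(\psi^{(i)}=\psi_i+a_i\cot\rho_i\) and
\(\chi^{(i)}=\chi_i-b_i\cot\rho_i\). These functions are harmonic for
\(0<\rho_i<\pi\).

Define \(g_p\) as follows, using fixed cutoff functions of \(\rho_i/s\).
\begin{enumerate}
\item On \(\rho_i\le2s\), take \(g_i\).
\item On \(2s\le\rho_i\le3s\), interpolate the metrics \(g_i\) and
\(g[\psi^{(i)},\chi^{(i)},\theta_i]\).
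\item On \(3s\le\rho_i\le4s\), interpolate the triples
\((\psi^{(i)},\chi^{(i)},\theta_i)\) and \((\psi,\chi,\theta)\).
\item Elsewhere, take \(g[\psi,\chi,\theta]\).
\end{enumerate}
Let \(\zeta\) be the cutoff of the third step, equal to one in the last
region, and put \(\xi_p=-\zeta\,d\varphi\). Both \(g_p\) and \(\xi_p\) are
invariant under \(\Gamma/\iota\). Lemma~\ref{lem:fields} gives
\begin{equation}\label{eq:mismatch}
s^j|\nabla^j(g_p-g_i)|+s^j|\nabla^j(g[\psi,\chi,\theta]-g_i)|\lesssim e_i
\qquad(s\le\rho_i\le5s).
\end{equation}
Here we used \(|\theta-\theta_i|\lesssim s|F|\lesssim e_i\), and
\(R^{-2}+d^{3/5}\lesssim e_i\) at the poles.

\subsection{Scale-adapted Sobolev norms}\label{subsec:norms}

On \(M\) we use the metric \(g_p\) and the measure \(dV_{g_p}/(4\pi\ee)\).
Away from the caps, this is close to the measure on \(S\) times the
probability measure on the fiber. A Schwarzschild cap corresponds to two
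indices, and each index receives half its measure. Write
\[
C_i=\{\rho_i\le s\},\qquad A_i=\{s\le\rho_i\le2s\},\qquad
\Omega=\{\rho_i\ge s\text{ for all }i\}.
\]
On the core of a cap, \(\rho_i\) denotes a function comparable to \(\ee\).
Let \(\langle\cdot\rangle_i\) be the mean over \(A_i\), taken in a radially
parallel frame. On \(S\) define the weights
\[
w=\sum\ee\rho_i^{-1}\one_{\rho_i<d},\qquad
\omega=D+\sum\ee(\rho_i+s)^{-2}\one_{\rho_i<d}.
\]

\begin{lemma}[Weighted inequalities]\label{lem:weights}
Let \(f,f'\in H^1(S)\).
\begin{enumerate}
\item If \(m_i\) is radial about \(p_i\), with \(0\le m_i\le A\ee^{-2}\) and
\(\int m_i\le A\ee\), then \(\int\sum m_if^2\lesssim A\|f\|_{H^1}^2\).
\item One has \(\|\omega f\|_2\lesssim R^{-1/2}\|f\|_{H^1}\).
\item One has
\(\bigl|4\pi\ee\sum'\langle ff'\rangle_i-\int_Sff'\bigr|
\lesssim R^{-1/2}\|f\|_{H^1}\|f'\|_{H^1}\).
\item The mean squares of \(f-\langle f\rangle_i\) over \(A_i\), or over the
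spheres \(\rho_i=s\), have sum at most \(C(R\ee)^{-1}\|\nabla f\|_2^2\).
\end{enumerate}
\end{lemma}

\begin{proof}
The Newton potential of \(m_i\) is \(O(A\ee/(\rho_i+\ee))\). The potential of
\(\sum m_i\) is thus \(O(A)\), and Schur's test gives the first assertion.
Where \(\rho_i\le\rho_j\) one has \(\rho_j\ge(\rho_i+r_{ij})/3\). Hence
\((\omega-D)^2\lesssim\sum m_i\), with
\[
m_i=\ee^2(\rho_i+s)^{-2}\sum_{j:\,r_{ij}<2d}(\rho_i+r_{ij}+s)^{-2},\qquad
\int m_i\lesssim\ee(R^{-1}+e_i)\lesssim\ee/R .
\]
Together with \(\|D\|_3\lesssim d^{2/3}\), this proves the second. Radial
integration and \(\mu-1=-\Delta U_0\) show that
\(4\pi\ee\sum q_i\one_{A_i}/|A_i|-1\) is the divergence of a field of size
\(O(\omega)\). The poles contribute \(O(1/R)\) by Hardy's inequality, which
gives the third. The last consists of the Poincar\'e and trace inequalities
on the disjoint annuli.
\end{proof}

These inequalities apply to tensors \(h\) on \(M\). Indeed, the root mean
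square of \(|h|\) over the fibers is defined outside balls of radius
\(C\ee\). It extends to \(S\) with \(H^1\)-norm \(O(\|h\|_{H^1})\), and the
Poincar\'e inequality at scale \(\ee\) controls the cores. Together with
\(H^1(S)\subset L^6\), this gives
\begin{equation}\label{eq:local}
\sum\int_{C_i}\frac{\ee^2|h|^2}{\rho_i^4}
+\sup_x\frac1{\ee^2}\int_{B(x,\ee)}|h|^2\lesssim\|h\|_{H^1}^2,\qquad
\|h\|_{L^2(\bigcup C_i)}=o(1)\|h\|_{H^1}.
\end{equation}

On \(\Omega\) one has \(z+w+|g_p-g_0|\lesssim1/R\). We identify \(T^*M\)
there with the pullback of \(T^*S\oplus\mathbb R\), using the symmetric
isometry between \(g_p\) and \(g_0\). The Levi-Civita connection differs from
the pullback connection by \(O(\omega)\). The fiber average \(\bar h\)
therefore extends from \(\Omega\) to \(S\), with
\begin{equation}\label{eq:avg}
\|\bar h\|_{H^1(S)}\lesssim\|h\|_{H^1},\qquad
\|h-\bar h\|_{L^2(\Omega)}\lesssim\ee\|h\|_{H^1}.
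\end{equation}

The spaces of corrections and sources have the norms
\[
\|h\|_{\cX}=\|h\|_2+\sum_{j=0}^4\ee^j\|\nabla^{j+1}h\|_2,\qquad
\|f\|_{\cY}=\|f\|_{H^{-1}}+\sum_{j=0}^3\ee^{j+1}\|\nabla^jf\|_2 .
\]
The metrics \(\ee^{-2}g_p\) have uniformly bounded geometry. More precisely,
\(\ee^{j+1}|\nabla^j\mathrm{Rm}|\) is \(O(1+\omega)\) on \(\Omega\) and
\(O(\ee\rho_i^{-2})\) on \(C_i\). These weights map \(H^1\) to \(L^2\).
Commuting derivatives and integrating by parts therefore gives
\begin{equation}\label{eq:elliptic}
\|h\|_{\cX}\lesssim\|h\|_{H^1}
+\sum_{j=0}^3\ee^{j+1}\|\nabla^j(\nabla^*\nabla h+\mathrm{Rm}*h)\|_2,
\end{equation}
where \(*\) is any fixed contraction.

\begin{lemma}[Products]\label{lem:products}
One has
\[
\begin{gathered}
\|h\|_\infty\lesssim\ee^{-1/2}\|h\|_{\cX},\qquad
\|\nabla h*h'\|_2\lesssim\ee^{-1/2}\|h\|_{\cX}\|h'\|_{H^1},\\
\|h*f\|_{\cY}\lesssim\ee^{-1/2}\|h\|_{\cX}\|f\|_{\cY},\qquad
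\|\nabla h*\nabla h'\|_{\cY}\lesssim\ee^{-1/2}\|h\|_{\cX}\|h'\|_{\cX}.
\end{gathered}
\]
\end{lemma}

\begin{proof}
Cover \(M\) by balls \(B\) of radius comparable to \(\ee\), with bounded
overlap. Each has measure comparable to \(\ee^3\). By \eqref{eq:local}, the
\(H^5\)-norm of \(h\) on a ball rescaled to unit size is
\(O(\ee^{-1/2}\|h\|_{\cX})\). This gives the first bound. Similarly,
\(\ee^3\sum_B\sup_B|\nabla h|^2\lesssim\|h\|_{\cX}^2\), and
\eqref{eq:local} for \(h'\) gives the second. The \(H^{-1}\) parts of the
last two bounds follow by duality. Their other parts follow by summing the
algebra inequality for \(H^3\) over the balls.
\end{proof}

\subsection{The Einstein residual}

Let \(\ns\) be the symmetrized derivative of a one-form, and put
\[
f_p=\Ric(g_p)-g_p-\ns\xi_p .
\]
For a metric \(g[\psi,\chi,\theta]\) with unit vertical vector \(e\), the
formulas for conformal changes and circle bundles give
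\begin{equation}\label{eq:curv}
\begin{aligned}
\chi\psi^5\Ric(e,e)&=\chi\Delta\psi-\psi\Delta\chi
+\tfrac12\chi^3\psi^{-5}|F|^2,\\
\chi\psi^5\Scal&=-6\chi\Delta\psi-2\psi\Delta\chi+6\chi\psi
-\tfrac12\chi^3\psi^{-5}|F|^2,\\
\chi\psi\,(\Ric|_{e^\perp})_0&=-\bigl(\nabla^2(\chi\psi)
-8\,d\psi\cdot d\chi\bigr)_0+O(|F|^2).
\end{aligned}
\end{equation}
The operators on the right are those of \(\gamma\). The subscript denotes
the trace-free part, and the dot is the symmetrized product. The mixed
components of \(\Ric\) are bounded multiples of \(d^*(\chi^3\psi^{-5}F)\).

\begin{proposition}[Residual of the background]\label{prop:residual}
For \(p\in\cD\), one has \(\|f_p\|_{\cY}\lesssim\ee^{1/2}/R\).
\end{proposition}

\begin{proof}
We first estimate the \(H^{-1}\)-norm. On the regions \(\rho_i\le2s\) the
residual is \(-g_p\), and their total measure is \(O(R^3\ee^2)\). On
\(2s\le\rho_i\le5s\) it is \(O(e_is^{-2})\) by \eqref{eq:mismatch}. Split
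\(e_i\) as in Lemma~\ref{lem:fields}. The part \(Cd^2\) contributes
\(O(Rd^2)\) by Lemma~\ref{lem:weights}(1). The other part contributes
\(O(s^{1/2}\sum e_i')=O(\ee^{1/2}/R)\) by the Sobolev inequality.

The rest of the residual is multiplied by a cutoff which vanishes for
\(\rho_i\le4s\). Call an expression \emph{negligible} if it is a contraction
of \(f_0+\nabla f_1\), where \(\|f_0\|_{6/5}+\|f_1\|_2\lesssim d^{8/5}\) on
\(\Omega\). Multiply such an expression by the cutoff and by bounded
coefficients with gradient \(O(\omega)\). By Lemma~\ref{lem:weights}, the
product has \(H^{-1}\)-norm \(O(R^{1/2}d^{8/5})=O(\ee^{1/2}/R)\).

On a cell of size \(d\), the \(L^2\)-mean of \(w\) is \(O(nd^2)\), and the
\(L^{6/5}\)-mean of \(\omega-D\) is \(O(nd)\). Also
\(\|D^2\|_{6/5}\lesssim d^{5/3}\) and \(\|\nabla^2\varphi\|_2\lesssim d\). By
\eqref{eq:fields}, we may therefore allow
\[
|f_0|\lesssim\omega D+nw+nz^2+\omega|\nabla\varphi|+(z+w)|\nabla^2\varphi|,
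\qquad |f_1|\lesssim zD+w .
\]
In particular, the product of \(\alpha\) or \(\beta\) with \(\nabla^2\alpha\),
\(\nabla^2\beta\), or \(\mu-1=-\Delta U_0\) is negligible. So is a bounded
term supported within \(d\) of the poles. Terms containing \(F\) are
\(O(\omega|F|)\). Since \(\|F\|_{L^2(\Omega)}^2\lesssim\ee/R\), they have
\(H^{-1}\)-norm \(O(\ee^{1/2}/R)\) by Lemma~\ref{lem:weights}(2). Write
\(\equiv\) for equality up to all these terms.

Away from the centers,
\begin{equation}\label{eq:lap}
\Delta\psi=\Delta\alpha+4\pi\sum a_i\nu(\rho_i),\qquad
\Delta\chi=\Delta\beta-4\pi\sum b_i\nu(\rho_i).
\end{equation}
Apart from the poles, the two sums with their factors \(4\pi\) equal
\(\frac\mu2(1+\beta-2\alpha)\) and \(\frac\mu2(1+2\beta-3\alpha)\), up to
\(O(nz^2+D^2)\). Hence
\(\chi\Delta\psi\equiv\Delta\alpha+\frac\mu2+u\) and
\(\psi\Delta\chi\equiv\Delta\beta-\frac\mu2-u\). Equations \eqref{eq:curv}
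and \eqref{eq:macro} now give
\[
\begin{aligned}
\Ric(e,e)-1&\equiv-\Delta u+\mu-1+\beta-7\alpha=0,\\
\Scal-4&\equiv-4\Delta\varphi+2\Delta u-2(\mu-1)-2\beta-10\alpha
=-\Delta\varphi .
\end{aligned}
\]

For the trace-free part, expand
\[
\chi\psi=1+\varphi+\alpha\beta
+\sum\bigl((1+\beta)a_i-(1+\alpha)b_i\bigr)k_i-\sum a_ib_jk_ik_j .
\]
The coefficient of \(k_i\) has gradient \(O(\ee)\). It vanishes at \(p_i\),
except at the poles, where it is \(O(\ee e_i)\). In \(d\psi\cdot d\chi\),
the terms containing \(d\alpha\) or \(d\beta\) are \(O(\omega D)\). There
remains \(\sum a_ib_j(\nabla^2(k_ik_j)-8\,dk_i\cdot dk_j)_0\). For \(i=j\) the
leading singularity cancels, since the bracket vanishes for \(1/\rho\) in
\(\mathbb R^3\). What is left is \(O(\ee^2/(d\rho_i^3))\). For \(i\ne j\) and
\(\rho_i\le\rho_j\), the term is \(O(\ee^2/(r_{ij}\rho_i^3))\). Consequently,
\[
\Ric(g_p)-g_p\equiv-\nabla^2\varphi
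+O\Bigl(\sum e_i\ee\rho_i^{-3}\one_{\rho_i<d}\Bigr),\qquad
\ns\xi_p\equiv-\nabla^2\varphi .
\]
Splitting \(e_i\) as before bounds the \(H^{-1}\)-norm of the last sum by
\(Cd^2\log(1/d)+C\ee s^{-1/2}/L\).

In this outer region the same formulas give
\[
\ee^j|\nabla^jf_p|\lesssim d^{-1}+\omega+\omega|F|
+\sum e_i\ee\rho_i^{-3}\one_{\rho_i<d}.
\]
On the annuli the corresponding bound is \(e_is^{-2}\). Split \(e_i\) once
more, and use \(\|\omega\|_2\lesssim1\) and \(\ee\omega\lesssim R^{-2}\).
Each of these bounds then has \(L^2\)-norm \(O(\ee^{-1/2}/R)\), as required.
\end{proof}

\subsection{The action of the background}

Write \(\check h=h-\frac12(\tr h)g_p\), and let \(Bh=\dv\check h\) be the
Bianchi operator of \(g_p\). Its adjoint is \(B^*\xi=-(\ns\xi)^\vee\). Define
\[
I(g)=\frac1{4\pi\ee}\int_M(2-\Scal_g)\,dV_g,\qquad
J_p(h)=I(g_p+h)+\tfrac12\|Bh+\xi_p\|_2^2 .
\]
The critical points of \(I\) are the metrics with \(\Ric(g)=g\).

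\begin{proposition}[Expansion of the action]\label{prop:action}
There is a number \(c_N'\), independent of \(p\in\cD\), such that
\(J_p(0)=c_N'-2\cE(p)+O(\ee/R^2)\).
\end{proposition}

\begin{proof}
Write \(\simeq\) for equality up to \(O(\ee/R^2)\) and terms independent of
\(p\). The region \(\rho_i\le3s\) is independent of \(p\) at a pole, and
contributes \(O(s^3)\) at the other centers. On the complement we use the
second line of \eqref{eq:curv} for the interpolated triple. The volume
density there is \(\chi\psi^5\).

The term containing \(F\) is \(\simeq0\). Indeed, its coefficient is
\(\frac12+O(1/R)\) and \(\|F\|_{L^2(\Omega)}^2\lesssim\ee/R\). Removing or
altering the balls about the Schwarzschild centers changes it by
\(O(R^3\ee\sum e_i^4)\).

The functions \(\psi-\psi^{(i)}\) and \(\chi-\chi^{(i)}\) are smooth at
\(p_i\). Denote their values there by \(\psi_i'\) and \(\chi_i'\). By Green's
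identity, the integral of \(6\chi\Delta\psi+2\psi\Delta\chi\) for the
interpolated functions over \(3s\le\rho_i\le4s\) is
\[
-24\pi b_i\psi_i'+8\pi a_i\chi_i'+O(se_i^2+s^3n(p_i)).
\]
The errors sum to \(O(\ee/R^2)\). Hence
\begin{equation}\label{eq:action}
I(g_p)\simeq\int_S(6\chi\Delta\psi+2\psi\Delta\chi)
+\sum(8\pi a_i\chi_i'-24\pi b_i\psi_i')
+\int_\Omega(2\chi\psi^5-6\chi\psi),
\end{equation}
where the Laplacians mean the smooth functions \eqref{eq:lap}. The special
choice of \(\psi_i,\chi_i\) at the poles produces only errors of size
\(O(\ee\|z\|_\infty)\) below.

In the first two terms of \eqref{eq:action}, the part quadratic in the
\(a_i,b_i\) is
\[
-32\pi\sum_{i\ne j}a_ib_jk_2(r_{ij})+c_d\sum a_ib_i
\simeq-8\pi\ee^2\sum_{i\ne j}q_iq_jk_2(r_{ij}).
\]
Here \(c_d=O(1/d)\) is a constant, and the error \(O(\ee\sum z(p_i)e_i)\) is
controlled by Lemma~\ref{lem:fields}. By \eqref{eq:k}, the part linear in
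the \(a_i,b_i\) is
\[
\begin{aligned}
&\sum\Bigl(8\pi\ee q_i\frac{\chi_i^2}{\psi_i^2}
+32\pi a_i(\nu\beta-\beta)(p_i)-32\pi b_i(\nu\alpha-\alpha)(p_i)\Bigr)\\
&\qquad=\int_S2\mu\,(1+2u+\beta^2-4\alpha\beta+3\alpha^2)
+O\Bigl(\int_Snz^3+zD^2\Bigr).
\end{aligned}
\]
In the quadratic terms we may replace \(\mu\) by \(1\), since
\(\mu-1=-\Delta U_0\) makes the error \(O(\int zD^2)\). The part without the
\(a_i,b_i\) is \(-8\int\nabla\alpha\cdot\nabla\beta\).

The last integrand in \eqref{eq:action} is
\[
-4-4u+4\alpha\beta+20\alpha^2+4\sum(a_i+b_i)k_i+O(z^3+zw+w^2).
\]
Since \(\|w\|_2\lesssim d^2\), its integral is
\(\simeq\int(4\alpha\beta+20\alpha^2)\) by \eqref{eq:cubic}. Likewise
\(\|\xi_p\|_2^2\simeq\int|\nabla\varphi|^2\), because
\(\|\nabla\varphi\|_4\lesssim\|z\|_2\). Adding these terms gives
\[
J_p(0)\simeq\int_S\bigl(2|\nabla u|^2-\tfrac32|\nabla\varphi|^2+8u^2
-12u\varphi+6\varphi^2+4u(\mu-1)\bigr)
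-8\pi\ee^2\sum_{i\ne j}q_iq_jk_2(r_{ij}).
\]
The Euler--Lagrange equations of this integral are \eqref{eq:macro}. Its
value is therefore \(2\int u(\mu-1)=-2\int\mu\,G\mu\), and
\eqref{eq:energy} completes the proof.
\end{proof}

\section{Uniform estimates for the Green operator}\label{sec:green}

We treat three operators of the form
\(\cP=\nabla^*\nabla-\cW+\lambda_0\) together. In the following table
\(\mathring W\) is the action of the Weyl tensor, and \(\kappa\) is the
capacity of a Schwarzschild cap, computed in Lemma~\ref{lem:correctors}.
\[
\begin{array}{l|ccc}
&\cW&\lambda_0&\kappa\\\hline
\text{functions}&0&-2&0\\
\text{one-forms}&0&-1&1\\
\text{trace-free symmetric tensors}&2\mathring W&2/3&4/3
\end{array}
\]
As \(N\to\infty\), the operator \(\cP\) is modeled by
\(\nabla^*\nabla+\lambda_0+\kappa\) on \(S\).

For \(v\in T_{p_i}S\), let \(y_{i,v}=(r-m_i)\,v\cdot x/|x|\) be the harmonic
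function of linear growth on the Schwarzschild cap. The tensors
\(\nabla^2y_{i,v}\) are its translation modes. Put
\(K_i(v)=\vartheta_i\nabla^2y_{i,v}\). Here \(\vartheta_i\) is a multiple of
a fixed nonnegative bump function of \(r/m_i\), normalized by
\begin{equation}\label{eq:K}
2\int_{C_i}\langle K_i(c),\nabla^2y_{i,v}\rangle=4\pi\ee\,c\cdot v .
\end{equation}
Let \(\mathcal K\) be the span of these tensors. A subscript \(\perp\)
denotes the subspace \(L^2\)-orthogonal to \(\mathcal K\); it imposes no
condition on functions or one-forms. For a family \(c=(c_i)\), write
\(\|c\|^2=4\pi\ee\sum'|c_i|^2\). No \(\Gamma\)-invariance is imposed on the
tensors in this section.

\subsection{The curvature term}

\begin{lemma}[Weyl curvature]\label{lem:weyl}
One has
\[
\begin{aligned}
\Bigl|\int_\Omega\langle\cW h,h'\rangle\Bigr|
&=o(1)\|h\|_{H^1}\|h'\|_{H^1},\\
\Bigl|\int_{C_i}\langle\cW h,h'\rangle\Bigr|
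&\lesssim\int_{C_i}\frac\ee{\rho_i^2}(|h||\nabla h'|+|\nabla h||h'|)
+\frac{\ee^2}{\rho_i^4}|h||h'| .
\end{aligned}
\]
In particular, \(\cP:H^1\to H^{-1}\) is uniformly bounded.
\end{lemma}

\begin{proof}
The product \(S\times S^1\) is conformally flat, and no nonzero Weyl tensor
is invariant under \(SO(3)\). On \(\Omega\), the tensor \(W\) is therefore a
fixed linear function of \((\nabla^2\psi)_0\) and \((\nabla^2\chi)_0\), up to
an error bounded by a multiple of
\[
\frac1R\Bigl(1+|\nabla^2\alpha|+|\nabla^2\beta|
+\sum\frac{\ee\one_{\rho_i<d}}{\rho_i^3}\Bigr)
+\omega^2+|\nabla F|+\sum\frac{e_i\one_{\rho_i<4s}}{s^2}.
\]
This error is \(o(1)\) as a bilinear form on \(H^1\). Indeed,
\(\nabla^2\alpha\) and \(\nabla^2\beta\) are bounded in \(L^2\).
Lemma~\ref{lem:weights}(1) applies to the two sums, with \(A\) of order
\(\log(1/d)\) and \(R/L\). Lemma~\ref{lem:weights}(2) applies to
\(\omega^2\), and Hardy's inequality at the poles applies to \(\nabla F\).

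The main terms have the form \(\int_\Omega\langle\nabla^2\psi,\Pi\rangle\),
and likewise for \(\chi\). Here \(\Pi\) is trace-free and is the fiber
average of an expression bilinear in \(h,h'\). Integrate by parts. The
interior term is \(O(\int\omega|\nabla\Pi|)\), which is small by
Lemma~\ref{lem:weights}(2). On \(\rho_i=s\) one has
\(d\psi=a_ik'(s)\,d\rho_i+O(\ee^{-1}L^{-2})\). The tensor \((d\rho_i^2)_0\)
has mean zero on the sphere. The trace and Poincar\'e inequalities thus
bound the first boundary term by \(C\int_{A_i}\omega|\nabla\Pi|\). The second
is \(O(\ee/R)\) times the mean of \(|\Pi|\) on the sphere, and
Lemma~\ref{lem:weights} bounds its sum over \(i\).

On either cap model, \(W\) is a fixed linear function of
\(\ee\nabla^2(1/\rho)\), up to \(O(\ee^2\rho^{-4})\). This leading term has
mean zero on every sphere, and the connection differs from the flat one by
\(O(\ee\rho^{-2})\). The Poincar\'e inequality on the spheres gives the
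second estimate. Boundedness follows from \eqref{eq:local}.
\end{proof}

\subsection{The cap estimate}

Let \([h]_i\) be the supremum of
\(\int\langle\nabla h,\nabla h'\rangle-\langle\cW h,h'\rangle\) over all
\(h'\in H^1_\perp\) supported in \(\rho_i<2s\) with \(\|\nabla h'\|_2\le1\).

\begin{lemma}[Uniform estimate on a cap]\label{lem:cap}
For every \(\delta>0\) there is \(C_\delta\) such that, for large \(N\), every
trace-free \(h\in H^1_\perp\) satisfies
\[
\int_{C_i}\frac{\ee^2|h|^2}{\rho_i^4}
\le\delta\int_{\rho_i\le2s}|\nabla h|^2
+C_\delta\bigl(\ee\langle|h|^2\rangle_i+[h]_i^2\bigr).
\]
\end{lemma}

\begin{proof}
Rescale the cap to unit size. If the assertion fails, there are tensors on
regions exhausting one of the two models, with \(\int\rho^{-4}|h|^2=1\) and
bounded Dirichlet energy, for which the last two terms tend to zero. The
models have cubic volume growth, and Hardy's inequality bounds
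\(\int\rho^{-2}(|h|-\langle|h|\rangle_i)^2\) by the Dirichlet energy. Hence
no mass of \(\rho^{-4}|h|^2\) escapes to infinity. A subsequence converges to
a nonzero \(h\) satisfying \eqref{eq:finite}. This limit is orthogonal to
the \(K_i(v)\), and \((\nabla^*\nabla-\cW)h=K_i(c)\) for some \(c\); on
\(\mathcal A\) the right side is zero. Pairing with \(\nabla^2y_{i,c}\) gives
\(c=0\). Propositions~\ref{prop:schw} and~\ref{prop:AH}, together with
\eqref{eq:K}, now give \(h=0\), a contradiction.
\end{proof}

\subsection{The homogenized operator}

Let \(H_c\) be the bounded solution on a Schwarzschild cap which is
asymptotic to the constant \(c\), as in Lemma~\ref{lem:correctors}. Green's
identity expresses its pairing with \(h\) as an integral over \(\rho_i=s\).
On that boundary, the normal derivative of \(H_c\) is \(\ee s^{-2}\) times a
bounded function with mean \(\kappa c+o(|c|)\). Lemma~\ref{lem:weights}(4)
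therefore gives
\begin{equation}\label{eq:flux}
\sump\int_{C_i}\langle\nabla h,\nabla H_{c_i}\rangle
-\langle\cW h,H_{c_i}\rangle
=4\pi\ee\kappa\sump\langle\bar h\rangle_i\cdot c_i+o(1)\|h\|_{H^1}\|c\|.
\end{equation}

Let \(\Phi\) be a fixed smooth section over \(S\), invariant under the deck
transformation. Define \(\Phi_p\) to be \(H_{\Phi(p_i)}\) on the
Schwarzschild caps \(C_i\), zero on the other two caps, and \(\Phi\) where
all \(\rho_i\ge2s\). Interpolate on the \(A_i\). Then \(\Phi_p\) is bounded in
\(H^1_\perp\). On a Schwarzschild annulus,
\(|\nabla\Phi_p|\lesssim1+\omega\), so \(\Phi_p-\Phi\) tends to zero in
\(H^1(\Omega)\). Combining \eqref{eq:flux} with
Lemmas~\ref{lem:weights}(3) and~\ref{lem:weyl}, we obtain
\begin{equation}\label{eq:hom}
\langle\cP h,\Phi_p\rangle
=\int_S\langle\nabla\bar h,\nabla\Phi\rangle
+(\lambda_0+\kappa)\langle\bar h,\Phi\rangle+o(1)\|h\|_{H^1}.
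\end{equation}

\begin{theorem}[Uniform inverse]\label{thm:inverse}
For each of the three operators, all large \(N\), and \(p\in\cD\),
\[
\|h\|_{H^1}\le C\sup\{\langle\cP h,h'\rangle:
h'\in H^1_\perp,\ \|h'\|_{H^1}\le1\}\qquad(h\in H^1_\perp).
\]
\end{theorem}

\begin{proof}
Denote the supremum by \(\varrho\). The caps are disjoint, so
\(\sum[h]_i^2\lesssim\varrho^2+\|h\|_2^2\). Lemma~\ref{lem:weights}(3) and
Hardy's inequality at the poles give
\(\ee\sum\langle|h|^2\rangle_i\lesssim\|h\|_2^2+o(1)\|h\|_{H^1}^2\). Test
with \(h'=h\), and use Lemmas~\ref{lem:weyl} and~\ref{lem:cap} with
\(\delta\) small. This yields \(\|h\|_{H^1}\lesssim\varrho+\|h\|_2\).

Suppose that \(\|h\|_{H^1}=1\) and \(\varrho\to0\) along a sequence with
\(N\to\infty\). By \eqref{eq:local}, \eqref{eq:avg}, and Rellich's theorem, a
subsequence of the \(\bar h\) has a nonzero weak limit \(h_\infty\). By
\eqref{eq:hom}, it satisfies
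\((\nabla^*\nabla+\lambda_0+\kappa)h_\infty=0\). For trace-free tensors this
operator is \(\nabla^*\nabla+2\), which is positive. For functions it is
\(-\Delta-2\), and \(2\) is not an eigenvalue of \(S\). For one-forms,
\(h_\infty\) is a parallel section of \(T^*S\oplus\mathbb R\), hence a
constant multiple of \(\theta\). It vanishes because the deck transformation
reverses \(\theta\). Each case is a contradiction.
\end{proof}

\section{The recursive construction of the Einstein metric}
\label{sec:recursion}

We first solve the gauge-fixed equation modulo \(\mathcal K\) for every
\(p\in\cD\). We then choose \(p\) and show that the solution is Einstein.

\subsection{The convergent recursion}

Put \(T=\Ric(g_p)-g_p=f_p+\ns\xi_p\). We claim that
\begin{equation}\label{eq:T}
\|T*h\|_{\cY}=o(1)\|h\|_{\cX},\qquad
\Bigl|\int T(\xi,\eta)\Bigr|=o(1)\|\xi\|_{H^1}\|\eta\|_{H^1}.
\end{equation}
For the term \(\ns\xi_p\), integrate by parts and use
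\(\ee^j|\nabla^j\xi_p|=o(1)\). For \(f_p\), use
Proposition~\ref{prop:residual} and Lemma~\ref{lem:products}. In the second
estimate one first writes \(f_p=(\nabla^*\nabla+1)\tilde f\), where
\(\|\tilde f\|_{\cX}\lesssim\|f_p\|_{\cY}\) by \eqref{eq:elliptic}.

Define \(E(h)\) by \(dI_{g_p+h}(h')=\langle E(h),h'\rangle\), with the
\(L^2\) product of \(g_p\). Then
\[
E(h)=\mathsf a_0(h)+\mathsf a_1(h)*T+\mathsf a_2(h)*\nabla^2h
+\mathsf a_3(h)*\nabla h*\nabla h,
\]
where the \(\mathsf a_j\) are universal power series, convergent for
\(|h|<1\). The formula for the variation of the Ricci tensor shows that the
gradient of \(J_p\) is
\begin{equation}\label{eq:gradient}
E(h)+B^*(Bh+\xi_p)=\check f_p+\mathcal L_ph+\sum_{j\ge2}Q_j(h,\ldots,h),
\end{equation}
where
\[
\mathcal L_ph=\tfrac12\bigl(\nabla^*\nabla h-2\mathring Wh
+\tfrac23(h-(\tr h)g_p)\bigr)^\vee+T*h .
\]
By Lemma~\ref{lem:products}, the multilinear map \(Q_j:\cX^j\to\cY\) has
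norm at most \((C\ee^{-1/2})^{j-1}\).

Apart from \(T*h\), the operator \(\mathcal L_p\) acts on the trace and the
trace-free part by multiples of the operators in
Theorem~\ref{thm:inverse}. That theorem and the Fredholm alternative invert
it on \(H^1_\perp\), modulo \(\mathcal K\). On \(\mathcal K\) the norms of
\(\cY\) and \(H^{-1}\) are uniformly equivalent, because the \(K_i(v)\) have
fixed shapes and disjoint supports. Using \eqref{eq:elliptic} and then
\eqref{eq:T}, we obtain a uniformly bounded operator
\[
\mathbb G_p:\cY\to\cX_\perp,\qquad
\mathcal L_p\mathbb G_pf-f\in\mathcal K .
\]

\begin{proposition}[Convergent recursion]\label{prop:recursion}
For \(p\in\cD\), define
\begin{equation}\label{eq:recursion}
h_1=-\mathbb G_p\check f_p,\qquad
h_n=-\mathbb G_p\sum_{j\ge2}\ \sum_{n_1+\cdots+n_j=n}
Q_j(h_{n_1},\ldots,h_{n_j}).
\end{equation}
Then \(\|h_n\|_{\cX}\le\ee^{1/2}(C/R)^n\). The sum \(h_p=\sum h_n\) is smooth
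and invariant under \(\Gamma/\iota\), and the gradient of \(J_p\) at \(h_p\)
lies in \(\mathcal K\). The function \(\mathcal F(p)=J_p(h_p)\) is
continuous on \(\cD\), smooth in its interior, and satisfies
\begin{equation}\label{eq:reduced}
\mathcal F(p)=c_N'-2\cE(p)+O(\ee/R^2).
\end{equation}
\end{proposition}

\begin{proof}
Choose \(b=C\ee^{-1/2}\) with \(\|\mathbb G_pQ_j\|\le b^{j-1}\), and put
\(x=b\|h_1\|_{\cX}\lesssim1/R\). By induction, \(b\|h_n\|_{\cX}\) is bounded
by the term of degree \(n\) in the solution of \(y=x+y^2/(1-y)\), namely
\[
y=\frac{2x}{1+x+\sqrt{1-6x+x^2}} .
\]
This series converges for \(x<3-2\sqrt2\), which proves the bound. Absolute
convergence allows regrouping, so
\(h_p=-\mathbb G_p(\check f_p+\sum Q_j(h_p,\ldots,h_p))\). The right side is
a contraction on a ball of radius \(c\ee^{1/2}\). Uniqueness in this ball
gives invariance, and the implicit function theorem gives smooth dependence
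on \(p\). Since \(H^5\subset C^{2,1/2}\), elliptic regularity gives
smoothness. On the segment from \(0\) to \(h_p\), the gradient
\eqref{eq:gradient} has \(H^{-1}\)-norm \(O(\ee^{1/2}/R)\). Thus
\(J_p(h_p)-J_p(0)=O(\ee/R^2)\), and Proposition~\ref{prop:action} gives
\eqref{eq:reduced}.
\end{proof}

\subsection{The Bianchi identity}

Write \(h=h_p\), \(E=E(h)\), and \(\xi=Bh+\xi_p\). We have solved
\begin{equation}\label{eq:projected}
E+B^*\xi=K,\qquad K|_{C_i}=K_i(c_i),
\end{equation}
with \(\Gamma\)-equivariant multipliers \(c_i\). In particular,
\(\|E\|_2\lesssim\|c\|+\|\xi\|_{H^1}\). Let \(P=\nabla^*\nabla-1\) be the
operator on one-forms. For a vector field \(\eta\), identified with a
one-form by \(g_p\), one has
\begin{equation}\label{eq:lie}
2B\ns\eta=-P\eta+T\eta,\qquad
\|\operatorname{Lie}_\eta(g_p+h)-2\ns\eta\|_2=o(1)\|\eta\|_{H^1}.
\end{equation}
The estimate follows from Lemma~\ref{lem:products}. Since \(I\) is invariant
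under diffeomorphisms, \(E\) is orthogonal to
\(\operatorname{Lie}_\eta(g_p+h)\). Equations \eqref{eq:T},
\eqref{eq:projected}, and \eqref{eq:lie} therefore give
\begin{equation}\label{eq:bianchi}
\langle P\xi,\eta\rangle=-2\langle K,\ns\eta\rangle
+o(1)(\|c\|+\|\xi\|_{H^1})\|\eta\|_{H^1}.
\end{equation}
By Theorem~\ref{thm:inverse} for one-forms,
\begin{equation}\label{eq:xi}
\|\xi\|_{H^1}\lesssim\|c\| .
\end{equation}
Thus \(c=0\) implies \(\xi=0\), and then \(E=0\).

\subsection{Variation of the centers}

The gauge depends on \(p\). For this reason the differential of
\(\mathcal F\) contains \(\xi\) as well as the multipliers. Let \(\xi_i\) be
the horizontal part of \(\langle\bar\xi\rangle_i\).

\begin{lemma}[Differential of the reduced action]\label{lem:dF}
At an interior point of \(\cD\), every tangent vector \(v=(v_i)\) satisfies
\[
d\mathcal F(v)=-4\pi\ee\sump(c_i+2\xi_i)\cdot v_i+o(1)\|c\|\|v\| .
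\]
\end{lemma}

\begin{proof}
A dot denotes differentiation along \(v\), and \(v_i=0\) at the poles. Put
\(v_*=\max|v_i|\lesssim\ee^{-1/2}\|v\|\). The kernel bounds in
Lemma~\ref{lem:fields} give \(|\dot\psi_i|+|\dot\chi_i|\lesssim v_*\).
Schur's test gives
\[
\Bigl\|\sum\frac{\ee|v_i|}{(\rho_i+\ee)^2}\Bigr\|_2^2
\lesssim\sum_{i,j}\frac{\ee^2|v_i||v_j|}{r_{ij}+\ee}\lesssim\|v\|^2 .
\]
Hence \(\dot\alpha,\dot\beta\) are \(O(\|v\|)\) in \(L^2(S)\), and
\(\dot\varphi\) is \(O(\|v\|)\) in \(H^2\). Since \(v_*\|w\|_2=o(\|v\|)\), the
functions \(\dot\psi,\dot\chi\) are \(O(\|v\|)\) in \(L^2(\Omega)\). Since also
\(a_i-b_i=o(\ee)\), one has \(\dot\psi+\dot\chi=\dot\varphi+o(\|v\|)\) there.

We identify the manifolds of nearby configurations as follows. Outside the
regions \(\rho_i\le2s\) of the Schwarzschild centers, use the identity. On a
Schwarzschild cap \(C_i\), use the homothety between the models, with frames
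and fiber coordinates transported in parallel. Compose it with the flow of
\(-\psi_i^2\nabla y_{i,v_i}\). On \(A_i\) the two identifications differ by a
vector field \(Z\) with \(|Z|+s|\nabla Z|\lesssim|v_i|/R+sv_*\), and we
interpolate there. By \eqref{eq:mismatch}, on \(s\le\rho_i\le4s\),
\[
|\dot g_p|\lesssim\frac{\ee|v_i|}{s^2}+v_*
+\sum_{0<r_{ij}<2d}\frac{\ee|v_j|}{r_{ij}^2}.
\]
The matrix in the last term has row sums \(O(\ee^{-1}L^{-2})\). The squared
\(L^2\)-norm of \(\dot g_p\) over all these annuli is therefore at most
\(C(R^{-1}+R^3\ee+R^3L^{-4})\|v\|^2\). Up to \(o(\|v\|)\) in \(L^2\), we thus
have
\begin{equation}\label{eq:gdot}
(\dot g_p)^\vee=
\begin{cases}
-2\nabla^2y_{i,v_i}&\text{on }C_i,\\
-\dot\varphi\,\gamma+(\dot\chi-7\dot\psi)\,\theta^2&\text{on }\Omega,
\end{cases}
\qquad \dot\xi_p=-\one_\Omega\,d\dot\varphi .
\end{equation}
In particular, \(\|\dot g_p\|_2\lesssim\|v\|\).

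Differentiating \(J_p(h_p)\) and using \eqref{eq:projected} gives
\[
d\mathcal F(v)=\langle K,\dot g_p\rangle
+\langle\nabla\xi,(\dot g_p)^\vee\rangle+\langle\xi,\dot\xi_p\rangle
+\langle K,\dot h\rangle+\langle\xi,\dot Bh\rangle
+O\Bigl(\int|\xi|^2|\dot g_p|\Bigr).
\]
The last three terms are \(o(1)\|c\|\|v\|\). For the first of them,
differentiate the condition \(h\perp\mathcal K\). This gives the bound
\(C\|h\|_\infty\sum|c_i|(\ee|v_i|+\ee^2v_*)\). For the other two, note that
\(\dot Bh=\dot g_p*\nabla h+\nabla\dot g_p*h\) and
\(|\xi|\lesssim|\nabla h|+o(1)\). After an integration by parts, both are
bounded by
\[
C\|\dot g_p\|_2\bigl(\||\xi||\nabla h|\|_2+o(1)\|\xi\|_{H^1}\bigr).
\]
Lemma~\ref{lem:products} and \eqref{eq:xi} apply to this expression.

Now insert \eqref{eq:gdot} in the first three terms, and discard errors of
the same size. By \eqref{eq:K}, the first is \(-4\pi\ee\sum'c_i\cdot v_i\).
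By \eqref{eq:flux} for the one-forms \(H_{v_i}=dy_{i,v_i}\), the caps
contribute \(-8\pi\ee\sum'\xi_i\cdot v_i\) to the second. On \(\Omega\), the
vertical component of \(\nabla\xi\) is a derivative along the fiber plus
\(O(\omega|\xi|)\), so the \(\theta^2\) term can be discarded. What remains
is
\[
-\int_\Omega\bigl(\dot\varphi\dv\bar\xi+\langle d\dot\varphi,\bar\xi\rangle\bigr).
\]
The same integral over \(S\) vanishes. The integral over
\(S\setminus\Omega\) is \(o(1)\|c\|\|v\|\), because this set has small
measure and \(\|\dot\varphi\|_{H^2}\lesssim\|v\|\).
\end{proof}

\begin{proposition}[Vanishing of the obstructions]\label{prop:vanish}
For large \(N\), one has \(c=0\) at every critical point of \(\mathcal F\) in
the interior of \(\cD\).
\end{proposition}

\begin{proof}
Suppose that \(c\ne0\) along a sequence with \(N\to\infty\), and divide \(c\)
and \(\xi\) by \(\|c\|\). The family \(v_i=c_i+2\xi_i\) is equivariant, so it
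is a tangent vector. Lemma~\ref{lem:dF} gives \(\|v\|=o(1)\). By
\eqref{eq:xi}, a subsequence of the \(\bar\xi\) has a weak limit
\(\xi_\infty\) in \(H^1(S)\).

Take \(\eta=\Phi_p\) in \eqref{eq:bianchi}. The vertical corrector is a
Killing form. On a Schwarzschild cap, \(\ns\Phi_p\) is therefore the
translation mode of the horizontal part of \(\Phi(p_i)\). By \eqref{eq:K},
\eqref{eq:hom}, and Lemma~\ref{lem:weights}(3),
\[
\int_S\langle\nabla\xi_\infty,\nabla\Phi\rangle
=-\lim4\pi\ee\sump c_i\cdot\Phi(p_i)
=2\int_S\langle\xi_\infty^{\mathrm{hor}},\Phi\rangle .
\]
The vertical part of \(\xi_\infty\) is thus harmonic and odd under
\(\iota\), so it is zero. The horizontal part is an eigenform of the Hodge
Laplacian of \(S\) with eigenvalue \(4\). Exact eigenforms have eigenvalues
\(j(j+2)\), and coexact ones have eigenvalues \((j+1)^2\), with \(j\ge1\). The
eigenspace for \(4\) consists of the Killing forms, none of which is
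\(\Gamma\)-invariant. Hence \(\xi_\infty=0\). Lemma~\ref{lem:weights}(3) now
gives \(\|(\xi_i)\|\to0\), which contradicts \(\|c\|=1\) and \(\|v\|\to0\).
\end{proof}

\subsection{The Einstein metric and its symmetries}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Let \(p\) maximize \(\mathcal F\) on the compact set \(\cD\). Comparison with
a minimizer of \(\cE\) in \eqref{eq:reduced} gives
\[
\cE(p)\le\min\cE+C\ee/R^2<\min\cE+\ee/L .
\]
Thus \(p\) is an interior critical point. Proposition~\ref{prop:vanish},
\eqref{eq:xi}, and \eqref{eq:projected} show that \(g_N=g_p+h_p\) satisfies
\(\Ric(g_N)=g_N\). Lemma~\ref{lem:top} identifies the two manifolds.
Proposition~\ref{prop:recursion} and Lemma~\ref{lem:products} give (4).

Let \(\eta\) be a Killing field of \(g_N\). By \eqref{eq:lie},
\(\|\ns\eta\|_2=o(1)\|\eta\|_{H^1}\). Then \eqref{eq:lie} and \eqref{eq:T}
give \(\|P\eta\|_{H^{-1}}=o(1)\|\eta\|_{H^1}\). Theorem~\ref{thm:inverse}
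holds for all one-forms, so \(\eta=0\). Einstein metrics are real
analytic~\cite{DK}. On a simply connected analytic Riemannian manifold, a
Killing field on a connected open set extends globally~\cite{Nomizu}. This
proves (1).

A proper connected subgroup of \(SO(4)\) fixes a vector or a complex
structure. The first is excluded by \(\Ric>0\). A compact Hermitian Einstein
four-manifold is K\"ahler, or carries the Page or Chen--LeBrun--Weber
metric~\cite{LeBrun}. With positive Einstein constant it is therefore a del
Pezzo surface, and \(b_2\le9\). Since \(b_2(M)=2N\), this proves (2).

On \(\Omega\) one has \(|g_N-g_0|\lesssim1/R\). The caps have diameter
\(O(s)\) and mutual distances at least \(cL\ee\gg s\), so they change lengths
of paths only by a factor \(1+o(1)\) and an additive \(O(s)\). The fibers
shrink, and the volume is \(4\pi\ee(2\pi^2+o(1))\). This proves (3).
\end{proof}

\begin{remark}[Scope of the construction]
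The isometry group of \(g_N\) is finite but not trivial, since it contains
\(\Gamma/\iota=\mathbb Z_2\times A_5\). The symmetry is used in
\eqref{eq:thomson}, in the positivity of \(G\), and in
Proposition~\ref{prop:vanish}. The threshold \(N_0\) comes from compactness
arguments and is not effective. The series is prescribed once \(p\) is
known, but the maximizing configuration is not identified and is not
claimed to be unique.
\end{remark}

\appendix
\section{Linear theory on the cap models}\label{app}

On a Ricci-flat manifold, the Lichnerowicz operator
\(\nabla^*\nabla-2\mathring W\) intertwines with the Laplacian on one-forms
through both \(\ns\) and \(\dv\). We determine its bounded solutions on the
Schwarzschild cap. On both caps we also determine the trace-free solutions
with
\begin{equation}\label{eq:finite}
\int|\nabla h|^2+\rho^{-2}|h|^2<\infty .
\end{equation}
Such a tensor is a limit of compactly supported tensors in this norm. The
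mean value inequality gives \(|h|=o(\rho^{-1/2})\). Moreover, \(\dv h\) is a
harmonic one-form in \(L^2\), so it is parallel and vanishes.

\subsection{Bounded solutions and capacities}

Identify the end of \eqref{eq:schw} with \(\mathbb R^3\times S^1\) through
the orthonormal polar frames.

\begin{lemma}[Correctors]\label{lem:correctors}
For each constant function, one-form, or trace-free symmetric tensor \(c\),
there is a \(\tau\)-invariant solution of \((\nabla^*\nabla-\cW)H_c=0\) with
\[
H_c=c-\frac mr\,T_c+O(m^2/r^2).
\]
The expansion can be differentiated. The coefficient \(T_c\) is a function
on \(S^2\) with mean \(\kappa c\), where \(\kappa=0\), \(1\), or \(4/3\)
respectively. In the tensor case, \(H_c\) is orthogonal to the \(K_i(v)\).
\end{lemma}

\begin{proof}
Let \(Y_\ell\) be a spherical harmonic of degree \(\ell\). For functions take
\(H_c=c\). For one-forms take \(d((r-m)Y_1)\) and the Killing form
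\(V\,d\tau\). All their components carry the factor \(1-m/r+O(m^2/r^2)\).

Trace-free tensors split under \(SO(3)\) into pieces of dimensions \(1\),
\(3\), and \(5\). By Schur's lemma it suffices to project \(T_c\) onto \(c\).

The field \(X=(r-8m^3/r^2)\partial_r\) is a smooth gradient with divergence
\(3\), so it is harmonic. To first order, \(\ns X-\frac34g\) is
\(\operatorname{diag}(-\frac34+\frac mr,\frac14-\frac mr,\frac14,\frac14)\),
with \(\tau\) first and \(r\) second. This gives \(\kappa=4/3\).

The one-form \((r-2m)Y_1\,d\tau\) is harmonic, and its symmetrized derivative
is \(V\,d(rY_1)\cdot d\tau\). The radial and tangential parts carry the
factors \(V\) and \(\sqrt V\), with weights \(\frac13\) and \(\frac23\). Again
\(\kappa=4/3\).

Finally, take the Hessian of the harmonic function \(((r-m)^2-m^2/3)Y_2\).
To first order its \(rr\) and mixed components carry the factor \(1-m/r\),
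with weights \(\frac2{15}\) and \(\frac25\). Its trace-free spherical part
carries \(1-2m/r\), with weight \(\frac25\), and its spherical trace is
unchanged. Thus \(\kappa=\frac2{15}+\frac25+\frac45=\frac43\).

The first and third solutions have angular degrees \(0\) and \(2\), and the
second is odd in \(\tau\). This proves the orthogonality.
\end{proof}

\subsection{The Schwarzschild kernel}

The translation modes appear in~\cite{GPY}, and infinitesimal rigidity of
Hermitian instantons is studied in~\cite{AA}. We give a direct proof of the
statement needed here.

\begin{proposition}[Schwarzschild kernel]\label{prop:schw}
On the Euclidean Schwarzschild manifold, every trace-free solution of
\(\nabla^*\nabla h=2\mathring Wh\) satisfying \eqref{eq:finite} is of the
form \(\nabla^2((r-m)Y_1)\).
\end{proposition}

\begin{proof}
Take \(2m=1\). Split \(h=h_0+h_1+h_2\), where \(h_0\) is a multiple of
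\(\operatorname{diag}(1,1,-1,-1)\) and \(h_1\) is the part mixing
\(\mathbb R^2\) with \(S^2\). The operator \(2\mathring W\) acts on the three
parts by \(4r^{-3}\), \(r^{-3}\), and \(-2r^{-3}\). The splitting is parallel
along \(\mathbb R^2\).

Suppose first that \(h_0\) has zero mean in \(\tau\). Direct calculation gives
\[
(-\Delta-r^{-3})r^{-1}=0,\qquad
\Bigl(-\Delta+\frac1{4V}-\frac4{r^3}\Bigr)\frac{\sqrt{r-1}}{r^2}
=\frac{(r-1)(r+2)}{4r^2}\,\frac{\sqrt{r-1}}{r^2}.
\]
The nonzero frequencies in \(\tau\) are at least \(\frac12\), and \(h_0\)
vanishes at \(r=1\). These two positive supersolutions show that the
derivatives along \(\mathbb R^2\) dominate the curvature terms of \(h_1\) and
\(h_0\) in \(\int|\nabla h|^2-2\langle\mathring Wh,h\rangle=0\). The
domination is strict for \(h_0\). Hence \(h_0=h_2=0\), and \(h\) is parallel
along \(S^2\). The \(\mathbb R^2\times\mathbb R^2\) components of the last
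condition give \(h_1=0\).

It remains to show that the \(\tau\)-average of \(h_0\) is that of a
translation mode. We may assume that \(h\) is \(\tau\)-invariant and of
angular degree \(\ell\). Its orthonormal components can be written as
\(h_{\tau\tau}=r^{-2}x(r)Y_\ell\) and \(h_{rr}=r^{-2}y(r)Y_\ell\), and they
determine \(h_0\). The functions \(x,y\) are analytic up to \(r=1\), equal
there, and \(o(r^{3/2})\) at infinity. The \(rr\) equation contains the
spherical divergence of \(h(\partial_r,\cdot)\), which we eliminate using
\(\dv h=0\). With \(\lambda=\ell(\ell+1)\), the \(\tau\tau\) and \(rr\)
equations become
\begin{equation}\label{eq:ode}
\begin{aligned}
r^2(r^{-2}Vx')'-(\lambda-2)r^{-2}x
&=\Bigl(\frac1{2r^4V}+\frac3{r^3}\Bigr)(x-y),\\
r^{-2}(r^2Vy')'-(\lambda-2)r^{-2}y
&=\Bigl(\frac1{2r^4V}+\frac{2V}{r^2}+\frac1{r^3}\Bigr)(y-x).
\end{aligned}
\end{equation}

For \(\ell\ge2\), both left sides are negative on \(r^{3/2}\). Hence
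\(\max(x,y)/r^{3/2}\) has no positive maximum in \(r>1\). A positive maximum
at \(r=1\) would give \(x'(1)+y'(1)\le3x(1)\). But the sum of the equations
gives \(x'(1)+y'(1)=2(\lambda-2)x(1)\). The same argument applies to
\(-h\), so \(x=y=0\).

For \(\ell=1\), the functions \(r^{-2}Vx'\), \(-r^2Vy'\), and \(x-y\) vanish at
\(r=1\). If \(x-y\not\equiv0\), we may assume it is positive just beyond
\(r=1\). By \eqref{eq:ode}, all three functions then remain positive and
increasing. Thus \(x\) grows at least like \(r^3\), which is excluded. Hence
\(x=y\) is constant. These are the components of a translation mode.

For \(\ell=0\), we may take \(h\) even in \(\tau\). Let \(f(r)\) be its
orthonormal spherical component. On \(r>1\), subtracting
\(\ns(rf\partial_r)\) leaves a Ricci-flat deformation which preserves the
area radius. By the linearized Birkhoff theorem, it is a change of mass plus
\(cV\,d\tau^2\). Therefore, for some constant \(c'\),
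\[
h_{\tau\tau}=\frac{f-c'}{2rV}+c,\qquad h_{\tau\tau}+h_{rr}=(rf)'+c .
\]
The trace condition and the decay give \(c=0\) and \(f=f(1)r^{-3}\).
Boundedness at \(r=1\) gives \(c'=f(1)\). Then
\(h_{\tau\tau}(1)=-\frac32f(1)\) and \(h_{rr}(1)=-\frac12f(1)\). These must be
equal, so \(h=0\).
\end{proof}

\subsection{The Atiyah--Hitchin kernel}

\begin{proposition}[Atiyah--Hitchin kernel]\label{prop:AH}
On \(\mathcal A\), every trace-free solution of
\(\nabla^*\nabla h=2\mathring Wh\) satisfying \eqref{eq:finite} vanishes.
\end{proposition}

\begin{proof}
Trace-free symmetric tensors form the bundle \(\Lambda^+\otimes\Lambda^-\),
and the hyper-K\"ahler triple trivializes \(\Lambda^+\). Thus \(h\) is a
triple of anti-self-dual forms annihilated by the Hodge Laplacian. Let
\(\phi\) be one of them. Integration by parts, justified by
\eqref{eq:finite}, shows that \(\phi\) is closed. For such forms
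\(|\nabla\phi|^2\ge\frac32|\nabla|\phi||^2\)~\cite{Seaman}, so
\(\Delta|\phi|^{1/2}\ge-C\rho^{-3}|\phi|^{1/2}\). The functions
\(\rho^{-7/8}\) and \(1+\rho^{-1/2}\) are strict supersolutions for large
\(\rho\). Since \(\phi\to0\), the maximum principle gives
\(|\phi|=O(\rho^{-7/4})\). Hence \(\phi\in L^2\).

We finish with an argument of Hitchin~\cite{Hitchin}. After projection we
may assume that \(\phi\) lies in a finite-dimensional representation of
\(SO(3)\). For a generator \(X\), the form
\(\operatorname{Lie}_X\phi=d(i_X\phi)\) is closed, anti-self-dual, and in
\(L^2\). Since \(|X|=O(\rho)\), Stokes' theorem with a cutoff shows that it
vanishes. Thus \(\phi\) is invariant. The principal isotropy group
\(\mathsf D\) acts on the tangent space by its four distinct characters, so
it fixes no nonzero two-form. Therefore \(\phi=0\).
\end{proof}

\end{document}
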